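\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\BL}{\mathcal{B}_\Lambda}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Xc}{\mathcal{X}}

\title{Sharp Interface Limits of the Allen--Cahn Equation\\ from Self-Intersecting Curves in 2D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Allen--Cahn equation in the plane, with a general double well potential, when the initial interface is a closed curve with self-intersections. The level set flow then fattens and does not determine the sharp interface limit. We prove that every smooth immersed curve shortening flow without triple points is such a limit, on its whole time interval. For an initial curve with $N$ transversal double points we also determine all limits for short times. Each crossing persists for a waiting time and then opens in one of two ways, and all choices occur. The limits therefore form an $N$-dimensional cube, which is the same for every potential. The proof combines a regularity theorem for Brakke flows near a cross with a topological choice of the initial values.
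\end{abstract}

\noindent\textbf{Mathematics Subject Classification (2020):} Primary 35K57; Secondary 35B25, 53E10, 49Q20.\\
\textbf{Key words:} Allen--Cahn equation, sharp interface limit, immersed curve shortening flow, fattening, Brakke flow

\tableofcontents

\section{Introduction}
Let $\eps>0$ and let $u^\eps:\R^2\times[0,\infty)\to[-1,1]$ solve the Allen--Cahn equation
\begin{equation}\label{AC}
\partial_tu^\eps-\Delta u^\eps+\frac1{\eps^2}f'(u^\eps)=0 .
\end{equation}
We assume that $f\in C^\infty(\R)$ satisfies
\[
f\ge0,\quad f(\pm1)=0,\quad f''(\pm1)>0,\quad f'\text{ has exactly one zero in }(-1,1).
\]
The standard example is $f(u)=\frac14(1-u^2)^2$, but $f$ need not be even. Equation \eqref{AC} is a model for the motion of phase boundaries \cite{AC}. It decreases the total mass of the energy measure
\[
\mu_t^\eps:=\frac1\sigma\Big(\frac\eps2|\nabla u^\eps|^2+\frac1\eps f(u^\eps)\Big)dx,\qquad\sigma:=\int_{-1}^1\sqrt{2f}.
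\]
For $\eps\to0$ this measure concentrates on curves which move by their curvature.

If the interface is smooth and embedded, convergence was proved by de Mottoni, Schatzman \cite{dMS} and Chen \cite{Chen}. Evans, Soner, Souganidis \cite{ESS} identified the limit for all times with the level set flow, provided that the latter does not develop an interior. Without this proviso, Ilmanen \cite{Ilm93}, Soner \cite{Soner} and Tonegawa \cite{Ton03} showed that subsequences converge to integral Brakke flows. Brakke flows are not unique, and these results leave open which of them occur. The classical example is a figure eight, whose level set flow fattens at once, cf.\ Evans, Spruck \cite{ES}.

The closest result known to us is due to Daniels-Holgate \cite{DH}. For the quartic potential he shows, by varying one parameter in the initial values, that every point of a fattened level set flow lies in the support of some limit of \eqref{AC}. He applies this to the figure eight among other examples. Crossing interfaces are also known in the stationary case. Examples are the saddle solution of Dang, Fife, Peletier \cite{DFP} and the four-ended solutions studied by Kowalczyk, Liu, Pacard \cite{KLP}. The saddle is unstable, cf.\ Schatzman \cite{Sch}. At a crossing the linearization of \eqref{AC} therefore has an eigenvalue of order $-\eps^{-2}$, and the spectral estimate used in \cite{dMS} is not available.

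In this paper we answer two questions: does the classical evolution of an immersed curve occur as a limit of \eqref{AC}, and which other limits are there? We call a family of curves a \emph{flow with reconnections} if it moves by curvature, has only transversal double points, and at finitely many times some of its crossings are replaced by two corners which move apart. Our results are the following.
\begin{enumerate}
\item Every smooth curve shortening flow of closed immersed curves without triple points is the limit of a family $(u^\eps)_{\eps>0}$ of solutions, with convergence of the energy measures. There is no restriction on the time interval, and self-tangencies are allowed. Every flow with reconnections is such a limit, too (Theorem \ref{th_real}).
\item Conversely, every limit which starts from a curve with $N$ transversal double points is a flow with reconnections, until the curvature blows up or a tangency or a triple point forms. On a short time interval the signed opening times map the set of all limits homeomorphically onto an $N$-dimensional cube (Theorem \ref{th_class}).
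\end{enumerate}
For a figure eight this gives the complete list of limits up to the singular time of the immersed flow (Corollary \ref{cor_eight}).

Section \ref{sec_prelim} collects what we need about Brakke flows. In Section \ref{sec_cross} we analyze them near a cross. The main point is that the two directions of a cross cannot drift at small scales. We prove this with an elementary \L ojasiewicz inequality, following the scheme of Simon \cite{Simon} in the form used for mean curvature flow by Schulze \cite{Schulze}. For triple junctions, which unlike crosses are stable, regularity theorems are due to Tonegawa, Wickramasekera \cite{TW} and Stuvard, Tonegawa \cite{ST}. In Section \ref{sec_space} we show that the opening times depend continuously on the flow. In Section \ref{sec_data} we put one parameter per crossing into the initial values and apply the Poincar\'e--Miranda theorem. This is a shooting argument in the spirit of Wa\.zewski \cite{Waz}, and it extends the one-parameter argument of \cite{DH}. No stationary solution is needed as a model for the crossing. The main theorems are stated and proved in Section \ref{sec_results}.

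\section{Preliminaries}\label{sec_prelim}
\subsection{Notation}
We write $B_r(x)$ for open discs and $B_r:=B_r(0)$. A \emph{curve} $\gamma$ is a smooth immersion of finitely many circles into $\R^2$. Its length measure, counted with multiplicity, is $|\gamma|$, and we use the same notation for lines. The function $\chi_\gamma$ equals $1$ at points of odd winding number and $-1$ elsewhere. A curve is \emph{generic} if all its self-intersections are transversal double points. In this case we identify it with its image $\Gamma$.

A \emph{graphical solution} over a line is a continuous function $h(x,t)$ which is Lipschitz in $x$, uniformly in $t$, and solves
\begin{equation}\label{graph}
\partial_th=\partial_x\arctan(\partial_xh)
\end{equation}
in the sense of distributions. The difference of two such solutions solves a uniformly parabolic linear equation in divergence form. By the De Giorgi--Nash and Schauder estimates, $h$ is smooth after the initial time, with interior estimates depending only on the Lipschitz constant.

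\subsection{Flows with Reconnections}
\begin{Definition}\label{def_rec}
Let $\Gamma_t$, $t\in[0,T)$, be generic curves whose track $\bigcup_t\Gamma_t\times\{t\}$ is bounded in space and closed in $\R^2\times[0,T)$. We call $(\Gamma_t)$ a \emph{flow with reconnections} if near every point $(x_0,t_0)$ of the track one of the following holds.
\begin{itemize}
\item[(R1)] The track is a graphical solution over the tangent line of $\Gamma_{t_0}$ at $x_0$.
\item[(R2)] $x_0$ is a double point, and the track is the union of two graphical solutions over the two tangent lines.
\item[(R3)] $x_0$ is a double point and (R2) holds for $t\le t_0$. For $t\ge t_0$ the track is the union of two graphical solutions $h^-\le h^+$ over one of the two bisectors of the tangent lines, and $h^-<h^+$ for $t>t_0$.
\end{itemize}
In case (R3) the crossing \emph{opens} at time $t_0$. Its \emph{sign} is the value of $\chi_{\Gamma_t}$ between $h^-$ and $h^+$.
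\end{Definition}
Double points move continuously and are never created, so they can be labelled by the double points $p_1,\dots,p_N$ of $\Gamma_0$. If the $i$-th one opens at time $\tau_i$ with sign $\omega_i$, we set
\[
c_i(t):=\omega_i\,(t-\tau_i)_+ .
\]
If it never opens, we set $c_i:=0$. Note that $|c_i(t)|\le t$ and that the difference of two functions of this form does not change sign. We write $c=(c_1,\dots,c_N)$.

\begin{Lemma}\label{lem_unique}
Two flows with reconnections on $[0,T)$ with the same initial curve and the same function $c$ coincide.
\end{Lemma}
\begin{proof}
Suppose that they agree on $[0,t_0]$, where $t_0<T$. At $t_0$ the same crossings open, with the same signs. Hence for a short time both flows are described by finitely many graphical solutions $h_j$ and $\tilde h_j$ over the same intervals $I_j$, with the same initial values. We can assume that they extend to slightly larger intervals, and that the graphs over some $I_j'\Subset I_j$ already cover the curves.

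The difference $w_j=\tilde h_j-h_j$ solves $\partial_tw_j=\partial_x(A_j\partial_xw_j)$ with $0<A_j\le1$. Testing with $w_j$ times the square of a cutoff function gives
\[
\int_{I_j'}w_j^2(x,t)\,dx\le C\int_{t_0}^t\int_{I_j}w_j^2\,dx\,dt' .
\]
Because of the Lipschitz bounds, $|w_j|$ is comparable to the distance from the point of the first curve to the corresponding branch of the second, and $dx$ is comparable to arc length. Therefore $\sum_j\int_{I_j}w_j^2\le C\sum_j\int_{I_j'}w_j^2$. Gronwall's inequality yields $w_j=0$, and the claim follows by continuity.
\end{proof}

\subsection{Brakke Flows with a Phase}
We call a Radon measure \emph{admissible} for a set $E$ of locally finite perimeter if it is the weight of an integral $1$-varifold with generalized curvature $H\in L^2_{\rm loc}$ whose multiplicity is odd exactly on $\partial^*E$, up to a set of zero length.

\begin{Definition}
For $\Lambda>0$ let $\BL$ be the class of pairs $(\mu_t,\chi(t))$, with $t$ in an interval $[t_0,\infty)$ or in $\R$, that have the following properties.
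\begin{itemize}
\item[(B1)] $(\mu_t)$ is an integral Brakke flow in $\R^2$ with $\mu_t(B_r(x))\le\Lambda r$ for all $x,r,t$. In particular, for $0\le\phi\in C_c^1$,
\begin{equation}\label{brakke}
\int\phi\,d\mu_t\Big|_{t=t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\big(-\phi|H|^2+\nabla\phi\cdot H+\partial_t\phi\big)\,d\mu_t\,dt.
\end{equation}
\item[(B2)] $\chi(t):\R^2\to\{\pm1\}$ satisfies $|D\chi(t)|\le2\mu_t$ for all $t$. For a.e.\ $t$ the measure $\mu_t$ is admissible for $\{\chi(t)=1\}$.
\item[(B3)] $\|\chi(t)-\chi(t')\|_{L^1(B_r(x))}\le\Lambda r|t-t'|^{1/2}$ for all $x,r,t,t'$.
\end{itemize}
The flow \emph{starts from} a curve $\Gamma$ if $t_0=0$, $\mu_0=|\Gamma|$ and $\chi(0)=\chi_\Gamma$.
\end{Definition}
The class $\BL$ is invariant under translations and parabolic rescalings. Convergence of flows means weak convergence of $\mu_t$ for every $t$, together with convergence of $\chi(t)$ in $L^1_{\rm loc}$, locally uniformly in $t$. We use the following known facts, cf.\ \cite{Brakke,Ilm94}.
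\begin{itemize}
\item[(F1)] For $0\le\phi\in C_c^2(\R^2)$ the function $\int\phi\,d\mu_t-C_\phi t$ is non-increasing. In particular, convergence to a flow that is continuous in $t$ is locally uniform in $t$. Moreover $\int_t^{t+r^2}\!\int_{B_r(x)}|H|^2\le C\Lambda r$. A disc without mass remains so while it shrinks by curvature.
\item[(F2)] By Huisken's monotonicity formula \cite{Huisken}, the integral $(4\pi r^2)^{-1/2}\int e^{-|y-x|^2/4r^2}d\mu_{t-r^2}(y)$ is non-decreasing in $r$. Its limit for $r\to0$ is the density $\Theta(x,t)$. After the initial time, $\Theta$ is upper semicontinuous, also under convergence of flows, and $\{\Theta\ge1\}$ is the space-time support. Tangent flows are self-similarly shrinking for $t<0$, and their densities are at most $\Theta(x,t)$ everywhere.
\item[(F3)] A limit of admissible measures with $H$ bounded in $L^2_{\rm loc}$ is admissible for the limit of the sets, by Allard \cite{Allard} and White \cite[Theorem 3.3]{White}. Together with the compactness theorem for Brakke flows, this shows that $\BL$ is sequentially compact.
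\item[(F4)] If flows converge to a static line of multiplicity one in a full space-time neighbourhood of a point, then near this point they are eventually smooth graphical solutions of multiplicity one, and they converge smoothly. This is Brakke's regularity theorem, see \cite{KT,Ton14}.
\end{itemize}
A point near which the flow is a single smooth graphical solution of multiplicity one is called \emph{regular}.

\begin{Lemma}\label{lem_basic}
\begin{enumerate}
\item An admissible measure has integer density at every point. Near a point of density one it is the length measure of a $W^{2,2}$-arc with curvature $H$. If $\mu_t$ is an admissible slice of a flow in $\BL$, after the initial time, then its density at $x$ is at most $\Theta(x,t)$.
\item If $\mu_{t_1}=|\ell|$ for a line $\ell$ and $\chi(t_1)$ changes sign across $\ell$, then $\mu_t=|\ell|$ for all $t\ge t_1$.
\item If $\Theta(x,t)=1$, then $(x,t)$ is regular. Near such a point, flows in $\BL$ that converge to the given one are eventually regular and converge smoothly.
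\item If $1<\Theta(x,t)<2$, then the slices shortly before $t$ have a small closed component of regular points. Moreover, $(x,t)$ is isolated in the part of the support with times $\ge t$.
\end{enumerate}
\end{Lemma}
\begin{proof}
\emph{Ad 1.} A tangent cone is stationary and integral, so it consists of finitely many rays. By (F3) their number, counted with multiplicity, is even. The density is half this number. At density one Allard's regularity theorem applies. For the last claim use (F2) with centre $(x,t+s)$ between the times $t-r^2$ and $t$. Then let $s\to0$ and afterwards $r\to0$.

\emph{Ad 2.} Comparison with large discs shows that the support stays in $\ell$. By (B2) and (B3) the phase does not change, and hence $\mu_t\ge|\ell|$. Now (F2) with centres on $\ell$ gives equality.

\emph{Ad 3.\ and 4.} Let $1\le\Theta(x,t)<2$. By 1.\ and (F2), the slice at time $-1$ of a tangent flow is a smooth, properly embedded shrinker of multiplicity one. Each component contributes at least $1$ to $\Theta$, so there is only one. It is a line if $\Theta=1$ and a circle otherwise \cite{AL}. In the first case the phase changes across the line, so by 2.\ the tangent flow is static for all times. Then (F4), applied at a sufficiently small scale, gives 3. In the second case every tangent flow is the shrinking circle, which is empty for $t>0$. The first claim in 4.\ follows from 3., and the second from the upper semicontinuity of $\Theta$.
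\end{proof}

\begin{Lemma}\label{lem_short}
Let $(\mu^k,\chi^k)\in\BL$ have initial time $0$. Suppose that in an open set $U$ the $\mu_0^k$ are length measures of embedded arcs which converge locally in $C^1$, with multiplicity one, and across which $\chi^k(0)$ changes sign. Let $t_k\downarrow0$. Then, locally in $U$ and for large $k$, the support at time $t_k$ consists of regular points and converges in $C^1$, with multiplicity one, to the same limit.
\end{Lemma}
\begin{proof}
Magnify by $t_k^{-1/2}$ around arbitrary points $(x_k,0)$, with $x_k$ in a compact subset of $U$. Every subsequential limit starts either from the empty set or from a line with a change of phase, parallel to the tangent of the limit arc. By (F1) and Lemma \ref{lem_basic}, 2.\ it is static. At time $1$ the convergence is smooth by Lemma \ref{lem_basic}, 3. Thus the slice at $t_k$ lies within distance $o(\sqrt{t_k})$ of the initial arcs. In each disc of radius $\sqrt{t_k}$ centred on them it is a single arc with almost the same tangent.
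\end{proof}

\subsection{Limits of the Allen--Cahn Equation}
\begin{Theorem}\label{th_AC}
Let $\eps_k\to0$ and let $u^{\eps_k}$ be solutions of \eqref{AC} with values in $[-1,1]$ and bounded initial energy. Then a subsequence of $(\mu^{\eps_k},u^{\eps_k})$ converges, in the above sense, to a pair $(\mu,\chi)$ on $[0,\infty)$. If $\mu_0(B_r(x))\le\Lambda_0r$ for all $x,r$ and some $\Lambda_0\ge1$, then $(\mu,\chi)\in\mathcal B_{C\Lambda_0}$ with an absolute constant $C$.
\end{Theorem}
We call such a pair a \emph{limit flow}. The theorem is known, and we only indicate how to obtain this form of it.
\begin{proof}
By \cite{Ilm93,Soner,Ton03} a subsequence of the energy measures converges for all $t$ to an integral Brakke flow. Moreover, the discrepancy $\xi=\frac\eps2|\nabla u|^2-\frac1\eps f(u)$ tends to zero in $L^1_{\rm loc}(\R^2\times(0,\infty))$. For a cutoff function $\psi$, equation \eqref{AC} gives
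\begin{equation}\label{locen}
\frac d{dt}\int\psi^2d\mu_t^\eps\le-\frac1{2\sigma}\int\psi^2\eps|\partial_tu|^2dx+C\int|\nabla\psi|^2d\mu_t^\eps .
\end{equation}
Hence \eqref{brakke} also holds for $t_1=0$, and (F2) yields (B1). For $\Psi(u)=\sigma^{-1}\int_{-1}^u\sqrt{2f}$ we have $|\nabla\Psi(u)|\,dx\le\mu_t^\eps$. We estimate $\partial_t\Psi(u)$ with the Cauchy--Schwarz inequality and \eqref{locen}. This gives the convergence of $u^{\eps_k}$, the bound $|D\chi(t)|\le2\mu_t$, and (B3).

The parity in (B2) is \cite[Theorem 2.3 (2d)]{TT}. Since it is stated there for particular initial values, we recall the argument. For a.e.\ $t$, along a subsequence, $\eps\int|\partial_tu|^2dx$ is bounded and $\xi\to0$ in $L^1_{\rm loc}(\R^2)$. At $\mu_t$-a.e.\ point the blow-up of $\mu_t$ is $m|\{x_2=0\}|$ in suitable coordinates, and the blow-up of $\chi(t)$ is constant on either side of this line. We have to show that $m$ is odd if and only if the two constants differ.

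A diagonal sequence of rescalings gives functions $v$ and parameters $\eps\to0$ with these limits. They satisfy $\xi\to0$, $\eps^2|D^2v|\le C$, and $\sqrt\eps\,(\Delta v-\eps^{-2}f'(v))\to0$ in $L^2_{\rm loc}$. Therefore the tensor $S=(\frac\eps2|\nabla v|^2+\frac1\eps f(v))I-\eps\nabla v\otimes\nabla v$ has $\operatorname{div}S\to0$ in $L^1_{\rm loc}$. Testing with $(0,\psi x_2)$ shows $\eps|\partial_1v|^2\to0$ in $L^1_{\rm loc}$. Then the first component of $\operatorname{div}S$ shows that, along a subsequence, the energy on almost every vertical segment across the line tends to $m\sigma$.

For small $b>0$, test the equation with $\psi^2(v-\operatorname{sign}v)$, cut off linearly where $1-2b\le|v|\le1-b$. This bounds the $\psi^2$-weighted energy of $\{|v|\ge1-b\}$ by $C$ times that of $\{1-2b\le|v|<1-b\}$, up to $o(1)$. By iteration the former is negligible for $b\to0$. Finally, on almost every vertical segment the integral of $|\xi|+\eps|\partial_1v|^2$ tends to zero. So near a point with $|v|\le1-b$ the $\eps$-rescaling of $v$ on the segment converges in $C^1$ to a solution of $v'^2=2f(v)$, which is a full monotone transition. Hence $m$ is the number of transitions, and this number has the asserted parity.
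\end{proof}

\section{Regularity near a Cross}\label{sec_cross}
Throughout this section $X=\ell_1\cup\ell_2$ is the union of two different lines through $0$, and $e_1,\dots,e_4$ are the unit vectors along its rays. Constants may depend on $X$ and $\Lambda$. The number $\eta\in(0,\frac1{10})$ is always small, depending on $X$.

We say that a measure is an \emph{$\eta$-star} in an annulus with centre $p$ if it is the length measure of four $C^1$-arcs crossing the annulus, such that along the $j$-th arc both $(x-p)/|x-p|$ and the unit tangent are within distance $\eta$ of $e_j$. For a slice of a flow we also require that all points of the space-time support in this annulus are regular.

\subsection{Time Slices}
\begin{Lemma}\label{lem_slice}
Let $\nu_k$ be admissible measures with $\nu_k\to|X|$ and $\sup_k\int_{B_2}|H|^2d\nu_k<\infty$. Then for large $k$ the measure $\nu_k$ is in $B_1$ the length measure of two $W^{2,2}$-graphs, which converge in $C^1$ to $\ell_1$ and $\ell_2$. In particular it has a point of density two.
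\end{Lemma}
\begin{proof}
Away from $0$ the convergence is in $C^1$ by Allard's theorem. After magnifying by factors that tend to infinity slowly, we may therefore assume $\int_{B_2}|H|^2d\nu_k\to0$. Then the total curvature of every regular arc in $B_2$ tends to zero.

Suppose that all points of the support in $B_1$ had density one. The arcs entering along two adjacent rays would be almost diameters, and so they would cross. This contradicts Lemma \ref{lem_basic}, 1. Hence there are points $p_k\to0$ of density at least two. By the monotonicity formula for varifolds, $\nu_k(B_r(p_k))/2r\to2$ uniformly in $r\in(0,\frac32]$.

Let $r_k$ be the infimum of all $r$ such that $\nu_k$ is an $\eta$-star in $\{r\le|x-p_k|\le1\}$. Then $r_k\to0$. Since the total curvature tends to zero, the tangents of the four arcs tend to $e_1,\dots,e_4$ uniformly. Assume $r_k>0$ along a subsequence, and magnify by $1/r_k$ around $p_k$. A limit is stationary with constant length ratios, so it is a cone. Outside $B_1$ it consists of four arcs with tangents $e_j$, so it is $|X|$. By Allard's theorem the star extends to the radius $r_k/2$, a contradiction.

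Thus $\nu_k$ consists of four $W^{2,2}$-arcs leaving $p_k$. The first variation has no atom at $p_k$, so their unit tangents at $p_k$ add up to zero. Four unit vectors in the plane with sum zero form two opposite pairs. Hence opposite arcs join to $W^{2,2}$-graphs.
\end{proof}

\subsection{A \L ojasiewicz Inequality}
In this subsection $(\mu,\chi)\in\BL$ is defined from time $-1$ on and satisfies $\Theta(0,0)\ge2$. For $s\ge0$ let $\nu_s$ be the slice at time $-e^{-s}$, magnified by $e^{s/2}$. With $\rho(y)=(4\pi)^{-1/2}e^{-|y|^2/4}$ and $V=H+\frac12y^\perp$ we set
\[
G(s):=\int\rho\,d\nu_s-2,\qquad D(s):=\int|V|^2\rho\,d\nu_s,\qquad d(\nu):=\sup_\psi\Big|\int\psi\rho\,d(\nu-|X|)\Big|.
\]
The supremum is over all $\psi\in C^1(\R^2)$ with $0\le\psi\le1$ and $|\nabla\psi|\le1$. Under the bound in (B1), $d(\nu)\to0$ is equivalent to $\nu\to|X|$. Moreover $0\le G(s)\le d(\nu_s)$. In the rescaled variables, \eqref{brakke} reads
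\[
\int\psi\rho\,d(\nu_{s_2}-\nu_{s_1})\le\int_{s_1}^{s_2}\!\!\int\big(-\psi|V|^2+\nabla\psi\cdot V\big)\rho\,d\nu_s\,ds .
\]
We apply this to $1$, $\psi$ and $1-\psi$ and obtain
\begin{align}
G(s_2)+\int_{s_1}^{s_2}D&\le G(s_1),\label{mono}\\
d(\nu_s)&\le d(\nu_0)+G(0)+C\int_0^s\sqrt D.\label{drift}
\end{align}

\begin{Lemma}\label{lem_star}
If $\mu_{-1}=|X|$, then $\mu_t=|X|$ for $t\in[-1,0)$. For every $\eta$ there is a $\delta>0$ such that, if $d(\mu_{-1})\le\delta$, then $\mu_t$ is an $\eta$-star in $\{\frac14\le|x|\le1\}$ for all $t\in[-\frac12,0]$.
\end{Lemma}
\begin{proof}
In the first case $G(0)=0$, so \eqref{mono} and \eqref{drift} give $d(\nu_s)=0$. Consequently every limit of flows with $d(\mu_{-1})\to0$ and $\Theta(0,0)\ge2$ is the static cross on $[-1,0)$. For $t\in(-1,0]$ such a limit has $\Theta=1$ on $X\setminus\{0\}$ and $\Theta=0$ outside $X$. The second claim follows from (F2), (F3) and Lemma \ref{lem_basic}, 3.
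\end{proof}

\begin{Lemma}\label{lem_loj}
There are $\delta_0,C>0$ such that for a.e.\ $s\ge1$ with $\sup_{s'\le s}d(\nu_{s'})\le\delta_0$ it holds
\[
G(s)\le C\big(D(s)+e^{-s}\big).
\]
\end{Lemma}
\begin{proof}
Since $G$ is bounded, we may assume $D(s)\le1$ and $R:=e^{s/2}\ge5$. Fix $\eta$. Lemma \ref{lem_star}, applied at the scales $e^{-s'/2}$ with $0\le s'\le s-1$, shows that $\nu_s$ is an $\eta$-star in $\{\frac12\le|y|\le R\}$. In $B_1$ we apply Lemma \ref{lem_slice}. Hence for small $\delta_0$ the measure $\nu_s$ consists in $B_R$ of two $W^{2,2}$-curves. Each passes through $B_\eta$, ends on $\partial B_R$, and has its tangent within distance $\eta$ of a fixed vector. The complement of $B_R$ contributes at most $Ce^{-R^2/8}$ to $G$. It is therefore enough to show for each of the two curves that
\begin{equation}\label{onecurve}
\int\rho\,dl\le1+CK,\qquad K:=D(s)+R^2e^{-R^2/4}.
\end{equation}

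Let $y(l)$ be the parametrization by arc length for which $y(0)$ is closest to the origin. Let $\mathbf t$, $\mathbf n$, $\kappa$ be the tangent, normal and curvature. We set $g=y\cdot\mathbf t$, $w=y\cdot\mathbf n$ and $v=V\cdot\mathbf n=\kappa+w/2$. Then
\[
\rho'=-\tfrac12g\rho,\qquad w'=-\kappa g=(\tfrac12w-v)g,\qquad\int v^2\rho\,dl\le D(s).
\]
Moreover $|g-l|\le\eta+2\eta^2|l|$, so that $\frac12\le g/l\le\frac32$ for $|l|\ge1$. For $l\ge4$ we get
\[
\Big(\frac{w^2\rho}l\Big)'=\Big[\Big(\frac{w^2}2-2wv\Big)\frac gl-\frac{w^2}{l^2}\Big]\rho\ge\Big(\frac{w^2}8-36v^2\Big)\rho .
\]
Integration up to the endpoint gives $w(4)^2+\int_{l\ge4}w^2\rho\le CK$. The same argument applies for $l\le-4$. On $[-4,4]$ we use $(w\rho)'=-vg\rho$. Altogether $\int w^2\rho\le CK$, and hence $\int\kappa^2\rho\le CK$.

Let $\vartheta$ be the angle from $\mathbf t(0)$ to $\mathbf t(l)$, so that $\vartheta'=\kappa$ and $\vartheta(0)=0$. Then $\vartheta^2\le CK$ on $[-1,1]$. For $l\ge1$ we have
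\[
(\vartheta^2\rho)'=\big(2\vartheta\kappa-\tfrac12g\vartheta^2\big)\rho\le\big(8\kappa^2-\tfrac18\vartheta^2\big)\rho,
\]
and we argue in the same way for $l\le-1$. Thus $\int\vartheta^2\rho\le CK$. Finally, $z=y\cdot\mathbf t(0)$ satisfies $z'=\cos\vartheta>0$ and $|z|\le|y|$. Therefore
\[
\int\rho\,dl=\int\rho\,dz+\int(1-\cos\vartheta)\rho\,dl\le1+\frac12\int\vartheta^2\rho\,dl,
\]
which proves \eqref{onecurve}.
\end{proof}

\begin{Proposition}\label{prop_drift}
For every $\delta>0$ there is a $\delta'>0$ such that $d(\nu_0)\le\delta'$ implies $d(\nu_s)\le\delta$ for all $s\ge0$.
\end{Proposition}
\begin{proof}
We may assume $\delta\le\min\{\delta_0,1\}$. Let $a=d(\nu_0)\le\delta$, and suppose that $d(\nu_s)\le\delta$ on $[0,n]$ for an integer $n\ge0$. For $1\le m\le n-1$, inequality \eqref{mono} and Lemma \ref{lem_loj} give
\[
(1+C^{-1})G(m+1)\le G(m)+e^{-m}.
\]
Hence $G(m)\le\min\{a,Cq^m\}$ for $m\le n$, with $C$ and $q<1$ independent of $n$. By \eqref{mono} we have $\int_m^{m+1}\sqrt D\le\sqrt{G(m)}$. Thus \eqref{drift} yields
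\[
d(\nu_s)\le2a+C\sum_{m=0}^\infty\min\{a,Cq^m\}^{1/2}\qquad\text{for }s\le n+1.
\]
The right hand side does not depend on $n$ and tends to zero with $a$. The claim follows by induction.
\end{proof}

\subsection{Smoothness of Crossings}
\begin{Theorem}\label{th_reg}
Let $(\mu^k,\chi^k)\in\BL$ satisfy $\mu_t^k\to|X|$ for $t\in(-1,0)$, and $\Theta_{\mu^k}(q_k,0)\ge2$ for a bounded sequence $(q_k)$. Let $L\ge1$. Then for large $k$ the flow $\mu^k$ is in $B_L\times[-\frac12,0]$ the union of two graphical solutions, which converge smoothly to $\ell_1$ and $\ell_2$.
\end{Theorem}
\begin{proof}
\emph{Step 1: Points with $\Theta\ge2$.} By Lemma \ref{lem_basic}, 3.\ the convergence is smooth on compact subsets of $(\R^2\setminus\{0\})\times(-1,0]$. Consider any point $(p,t)\in\overline{B_{2L}}\times[-\frac34,0]$ with $\Theta_{\mu^k}(p,t)\ge2$. Then $p=o(1)$, and by (F1) the slice at time $t-\frac1{16}$ tends to $|X|$, uniformly in the choice of the point. Proposition \ref{prop_drift} therefore implies:
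\begin{itemize}
\item[($*$)] For any such points $(p_k,t_k)$ and any $r_k\in(0,\frac14]$, the flows magnified by $1/r_k$ around $(p_k,t_k)$ converge to $|X|$ at all times in $[-1,0)$.
\end{itemize}
By Lemma \ref{lem_star}, for large $k$ the slice $\mu_t^k$ is thus an $\eta$-star in $\{0<|x-p|\le\frac14\}$. Moreover, all points $(x,t')$ of the support with $0<|x-p|\le\frac14$ and $0\le t-t'\le\frac12|x-p|^2$ are regular.

\emph{Step 2: There is such a point at every time.} The set $S_k\subset[-\frac34,0]$ of times with such a point is closed, and it contains $0$ for large $k$. Suppose that it is not the whole interval for infinitely many $k$. Then there are $t_k\in S_k$ and $r_k\le\frac14$ with $(t_k-r_k^2,t_k)\subset[-\frac34,0]\setminus S_k$. We magnify as in ($*$). By (F1) there are times in $(-\frac34,-\frac14)$ at which the rescaled slices satisfy the assumptions of Lemma \ref{lem_slice}. They have a point of density two, and $\Theta\ge2$ there by Lemma \ref{lem_basic}, 1. This is a contradiction.

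Now fix a large $k$. For every $t\in[-\frac34,0]$ the slice consists in $B_{2L}$ of two graphs over $\ell_1$ and $\ell_2$ with slope at most $2\eta$. They meet in one point $p(t)$, all other points are regular, and $|p(t)-p(t')|\le2|t-t'|^{1/2}$ by the end of Step 1.

\emph{Step 3: The path of $p$ is removable.} Let $h(x,t)$ be one of the two graph functions, on a fixed interval, and let $a(t)$ be the $x$-coordinate of $p(t)$. The function $h$ is continuous and solves \eqref{graph} classically for $x\ne a(t)$. For a.e.\ $t$ the slice is admissible. As at the end of the proof of Lemma \ref{lem_slice}, it follows that $h(\cdot,t)\in W^{2,2}$. By (F1) the function $m(t):=\|\partial_x^2h(\cdot,t)\|_{L^2}$ is square integrable.

Let $F=\partial_x\arctan(\partial_xh)$. For small $r>0$ put $w=h(\cdot,t+r^2)-h(\cdot,t)$. Outside $J=[a(t)-2r,a(t)+2r]$ we have $w=\int_t^{t+r^2}F\,dt'$. If $J'$ is an adjacent interval of the same length, then by scaling
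\[
\|w\|_{L^1(J)}\le C\|w\|_{L^1(J')}+Cr^2\|w''\|_{L^1(J\cup J')}.
\]
With $|F|\le|\partial_x^2h|$ and H\"older's inequality we conclude
\[
\frac1{r^2}\Big\|w-\int_t^{t+r^2}\!F\,dt'\Big\|_{L^1}\le C\sqrt r\,\Big(m(t)+m(t+r^2)+\frac1{r^2}\int_t^{t+r^2}\!m\,dt'\Big).
\]
We integrate in $t$ and let $r\to0$. This gives $\partial_th=F$ in the sense of distributions, so $h$ is a graphical solution. The graphs converge uniformly for $k\to\infty$, and hence smoothly by the interior estimates.
\end{proof}

\begin{Corollary}\label{cor_cross}
Let $(\mu^k,\chi^k)\to(\mu,\chi)$ in $\BL$. Suppose that $\mu$ has the form {\rm(R2)}, with multiplicity one, in a neighbourhood of a point $(x_0,t_0)$ after the initial time. Then in a fixed neighbourhood of this point $\mu^k$ is for large $k$ the union of two graphical solutions, which converge smoothly.
\end{Corollary}
\begin{proof}
Let $X$ be the tangent cross. By the interior estimates it suffices to find $r>0$ such that, for large $k$, the flow $\mu^k$ consists in $B_r(x_0)\times(t_0-\frac{r^2}8,t_0+\frac{r^2}8)$ of two graphical solutions with slope at most $\eta$. If there is no such $r$, a diagonal sequence of rescaled counterexamples converges to $|X|$ at all times. By (F1) and Lemma \ref{lem_slice} these flows have points with $\Theta\ge2$ in $B_1\times(\frac18,\frac14)$. After a shift in time, Theorem \ref{th_reg} gives a contradiction.
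\end{proof}

\subsection{Opening of a Crossing}
\begin{Theorem}\label{th_open}
For every $\eta$ there are $\delta,t_1>0$ with the following property. Let $(\mu,\chi)\in\BL$ have initial time $0$. Suppose that in $B_{1/\delta}$ the slice $\mu_0$ is the length measure of two smooth graphs over $\ell_1,\ell_2$ through $0$ with slope at most $\delta$, across which $\chi(0)$ changes sign. Then there is a $\tau\in[0,t_1]$ such that in $B_1$, with multiplicity one,
\begin{enumerate}
\item for $t\in[0,\tau]$ the flow consists of two graphical solutions over $\ell_1,\ell_2$ with slope at most $2\eta$;
\item if $\tau<t_1$, then for $t\in[\tau,t_1]$ it consists of two graphical solutions over a bisector of $X$, which are disjoint for $t>\tau$. Their slope is bounded in terms of $X$.
\end{enumerate}
\end{Theorem}
Since $\eta$ is small, the graphs in 2.\ are also Lipschitz graphs over a bisector of the tangent cross at time $\tau$. So in $B_1\times[0,t_1)$ the flow has the local form required in Definition \ref{def_rec}.
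\begin{proof}
By Lemma \ref{lem_short} there is a $t_*\in(0,1)$ such that, for small $\delta$ and $0<t\le t_*$, the slice $\mu_t$ is an $\eta$-star in $\{\frac14\le|x|\le1\}$. The assumptions persist under magnification. Hence
\begin{equation}\label{outer}
\mu_t\text{ is an $\eta$-star in }\{\sqrt{t/t_*}\le|x|\le1\}\qquad\text{for }0<t<t_*.
\end{equation}
We set $t_1=\eta^2t_*$. Let $S$ be the relatively closed set of times $t\in(0,t_1]$ for which $\Theta(q,t)\ge2$ at some $q\in B_1$. Let $\tau=\sup S$, and $\tau=0$ if $S$ is empty.

\emph{Ad 1.} We claim that for small $\delta$ and every $t\in S$ the flow consists in $B_{2\sqrt{t/t_*}}\times[\frac t2,t]$ of two crossing graphical solutions with slope at most $\eta$. Otherwise take counterexamples with $\delta_k\to0$ and magnify by $t_k^{-1/2}$. A subsequence converges to a flow with $\mu_0=|X|$. By \eqref{outer} the rescaled points $q_k$ are bounded, so the limit has $\Theta(q,1)\ge2$ for some $q$. Now (F2) gives $\sum_je^{-\operatorname{dist}(q,\ell_j)^2/4}\ge2$, and thus $q=0$. By Lemma \ref{lem_star} the limit is static on $[0,1)$. Theorem \ref{th_reg} gives a contradiction. The claim shows that $S=(0,\tau]$, and together with \eqref{outer} it proves 1.

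\emph{Ad 2.} In $B_1\times(\tau,t_1]$ we have $\Theta<2$. We first show that no slice there has a closed component of regular points. By \eqref{outer} such a component lies in $B_\eta$. We follow it backwards in time. By Lemma \ref{lem_basic}, 4.\ it can accumulate only at regular points as long as $t>\tau$, so it continues as a smooth closed component down to $\tau$. The enclosed area increases backwards in time. On the other hand, by (F1) the component approaches the two crossing graphs for $t\downarrow\tau$. Every point of $B_1$ outside these graphs can be joined to $\partial B_1$ without meeting them. Hence the enclosed area tends to zero, a contradiction.

By Lemma \ref{lem_basic}, 3.\ and 4., all points of the support in $\overline{B_1}\times(\tau,t_1]$ are therefore regular. Each slice consists of two disjoint arcs. They join adjacent ends of the star, and the pairing does not depend on $t$. Choose coordinates along the bisectors such that $X=\{x_2=\pm mx_1\}$ and one of the arcs, $A_t$, joins the two upper ends. Let $h^+(\cdot,\tau)$ be the maximum of the two branches at time $\tau$, written as graphs over the $x_1$-axis. Away from the double point, the slices converge in $C^1$ for $t\downarrow\tau$ by Lemma \ref{lem_short}. Hence $A_t$ tends to the graph of $h^+(\cdot,\tau)$, whose slope is at most $2m$.

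Let $b\in\R^2$ satisfy $|b_2|>2m|b_1|$. By the above, $A_t\cap(A_t+b)=\emptyset$ for $t$ close to $\tau$. By \eqref{outer} and since $\eta$ is small, a chord of $A_t$ with an endpoint outside $B_{1/2}$ has slope at most $2m$. A first contact of $A_t$ and $A_t+b$ would therefore occur at interior points of both arcs. This is excluded by the strong maximum principle. Thus $A_t$ is a graph with slope at most $2m$ for all $t\in(\tau,t_1]$. The lower arc is treated in the same way.
\end{proof}

\section{Flows Starting from a Generic Curve}\label{sec_space}
Let $\Gamma$ be a generic curve with double points $p_1,\dots,p_N$. For a flow $(\mu,\chi)\in\BL$ starting from $\Gamma$, let $T_{\max}$ be the supremum of all $T$ such that $\mu_t=|\Gamma_t|$ on $[0,T)$ for a flow with reconnections $(\Gamma_t)$. By (B2) and (B3), on this interval
\begin{equation}\label{phase}
\chi(t)=\chi_{\Gamma_t}\quad\text{and}\quad2\mu_t=|D\chi(t)|.
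\end{equation}
By (F1) the support stays in the convex hull of $\Gamma$ for all times, and $\chi=-1$ outside of it.

\begin{Lemma}\label{lem_cont}
\begin{enumerate}
\item There is a $T_0=T_0(\Gamma,\Lambda)>0$ such that $T_{\max}>T_0$ for all these flows.
\item Let $(\Gamma_s)_{s\in[0,T)}$ be a flow with reconnections, let $t<T$, and suppose $\chi(s)=\chi_{\Gamma_s}$ for $s\le t$. Then $T_{\max}>t$ and $\mu_s=|\Gamma_s|$ for $s\le t$.
\end{enumerate}
\end{Lemma}
\begin{proof}
\emph{Ad 1.} Apply Theorem \ref{th_open}, after magnification, in a small disc around each $p_i$. Outside smaller discs, Lemma \ref{lem_short} shows that the slices are regular graphs of small slope over $\Gamma$, on a time interval independent of the flow.

\emph{Ad 2.} Suppose $t':=T_{\max}\le t$. By \eqref{phase} we have $\mu_s=|\Gamma_s|$ for $s<t'$. By (B2) and (F1),
\[
|\Gamma_{t'}|=\tfrac12|D\chi(t')|\le\mu_{t'}\le\lim_{s\uparrow t'}\mu_s=|\Gamma_{t'}|.
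\]
So 1.\ applies with initial time $t'$. The two pieces join to a flow with reconnections beyond $t'$, a contradiction. The identity for $\mu_s$ follows from \eqref{phase}.
\end{proof}

In particular $T_{\max}=T_{\max}(\chi)$ and the function $c=c(\chi,t)$, $t<T_{\max}$, depend only on the phase. Let $\Xc$ be the space $C([0,\infty);L^1_{\rm loc}(\R^2))$, with a metric for locally uniform convergence. Let $\Lc\subset\Xc$ be the set of phases of all flows in $\BL$ starting from $\Gamma$. It is compact by (F3).

\begin{Proposition}\label{prop_cont}
The set $\Oc=\{(\chi,t):t<T_{\max}(\chi)\}$ is open in $\Lc\times[0,\infty)$, and $c:\Oc\to\R^N$ is continuous.
\end{Proposition}
\begin{proof}
Let $\chi^k\to\chi$ in $\Lc$ and $T_0\le t'<T_{\max}(\chi)$. It suffices to show, along a subsequence, that $T_{\max}(\chi^k)>t'$ and that $c(\chi^k,\cdot)\to c(\chi,\cdot)$ uniformly on $[0,t']$. By (F3) we may assume that the flows converge. Let $(\Gamma_t)$ be the flow with reconnections given by the limit.

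On $[0,T_0]$ all flows have the required form by Lemma \ref{lem_cont}. For $t\in[T_0,t']$ their supports converge to the track of $(\Gamma_t)$ by (F2). Near a point of type (R1) or (R2) they have the same form and converge smoothly, by Lemma \ref{lem_basic}, 3.\ and Corollary \ref{cor_cross}.

Let $(p,\tau)$ be a point of type (R3) with $\tau>0$. Let $X$ be its tangent cross, and let $\delta,t_1$ be given by Theorem \ref{th_open}. For small $r$, no crossing opens at the time $s=\tau-r^2t_1/2$. The curve $\Gamma_s$, centred at its double point near $p$ and magnified by $1/r$, satisfies the assumption of that theorem with $\delta/2$. The slices $\mu_s^k$ converge smoothly. So for large $k$ they satisfy the assumption with $\delta$, after centring at their own double point. The theorem then describes $\mu^k$ in a fixed neighbourhood of $(p,\tau)$. By compactness of the track, $T_{\max}(\chi^k)>t'$ for large $k$.

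Along the path of the $i$-th double point, at positive times before $\tau_i$, the convergence is smooth. Hence the $i$-th crossing of $\mu^k$ is present at any such time if $k$ is large. If $\tau_i<t'$, then at any fixed time shortly after $\tau_i$ the slices near this crossing converge smoothly to two disjoint arcs. By Theorem \ref{th_open}, the $i$-th crossing of $\mu^k$ has then opened, with the same pairing of the ends and thus with the same sign. This proves the convergence of $c_i$.
\end{proof}

We denote by $\Lc_i^\pm=\{\chi\in\Lc:c_i(\chi,T_0)=\pm T_0\}$ the compact set of phases for which the $i$-th crossing opens at time zero with sign $\pm1$.

\section{Construction of the Initial Values}\label{sec_data}
We now fix $\Lambda=\Lambda(\Gamma)$ as the constant from Theorem \ref{th_AC} for initial measures that are bounded by $|\Gamma|$ plus the length measures of $N$ arbitrary circles. It does not depend on $f$. Every limit flow starting from $\Gamma$ has its phase in $\Lc$.

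\begin{Theorem}\label{th_degree}
Let $\Phi:\Lc\to\R^N$ be continuous with $\pm\Phi_i\ge0$ on $\Lc_i^\pm$ for $i=1,\dots,N$. Then there are solutions $(u^\eps)_{\eps>0}$ of \eqref{AC}, whose initial energies tend to the length of $\Gamma$, such that every limit flow of this family starts from $\Gamma$ and satisfies $\Phi(\chi)=0$.
\end{Theorem}

The initial values are obtained by adding or removing a small disc at each crossing. Let $\theta_0$ be the increasing solution of $\theta_0'=\sqrt{2f(\theta_0)}$ with $\theta_0(0)=0$, and let $d_\Gamma=\chi_\Gamma\operatorname{dist}(\cdot,\Gamma)$. For small $\delta>0$ and $a\in Q:=[-1,1]^N$ we define
\[
\tilde z=\max\big\{d_\Gamma,\ \delta a_i-|x-p_i|:a_i>0\big\},\qquad z_{\delta,a}=\min\big\{\tilde z,\ \delta a_i+|x-p_i|:a_i<0\big\}.
\]
Since $|d_\Gamma|\le|x-p_i|$, the $i$-th term has no effect in the limit $a_i\to0$. Hence $z_{\delta,a}$ depends continuously on $a$ in the supremum norm. Also $|z_{\delta,a}-d_\Gamma|\le\delta$. Let $u^\eps_{\delta,a}$ be the solution of \eqref{AC} with initial value $\theta_0(z_{\delta,a}/\eps)$. For fixed $\eps$ and $\delta$ the map $a\mapsto u^\eps_{\delta,a}\in\Xc$ is continuous.

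The initial energy density is $(\sigma\eps)^{-1}\theta_0'(z_{\delta,a}/\eps)^2$. It is bounded by the sum of the same expressions for $d_\Gamma$ and for the signed distances to the circles $\partial B_{\delta|a_i|}(p_i)$. The coarea formula and the exponential decay of $\theta_0'$ therefore give the following.
\begin{itemize}
\item[(I1)] If $\delta$ is fixed, $\eps_k\to0$ and $a^k\to a$, then every limit flow satisfies $\mu_0\le|\Gamma|+\sum_i|\partial B_{\delta|a_i|}(p_i)|$, $\operatorname{spt}\mu_0\subset\{z_{\delta,a}=0\}$ and $\chi(0)=\operatorname{sign}z_{\delta,a}$. In particular it belongs to $\BL$.
\item[(I2)] If $\delta_k,\eps_k\to0$ and $a^k\in Q$, then the initial energies tend to the length of $\Gamma$, and every limit flow starts from $\Gamma$. Likewise, every limit for $\delta\to0$ of flows as in (I1) starts from $\Gamma$.
\end{itemize}
In (I2) the lower bound for $\mu_0$ comes from (B2).

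\begin{Lemma}\label{lem_face}
For every $i$,
\[
\lim_{\delta\to0}\ \limsup_{\eps\to0}\ \sup_{a\in Q,\ a_i=\pm1}\operatorname{dist}_\Xc(u^\eps_{\delta,a},\Lc_i^\pm)=0 .
\]
\end{Lemma}
\begin{proof}
We treat $a_i=1$, since the other case is symmetric. By compactness and (I2) it suffices to prove the following: if flows $\mu^k$ as in (I1), with $a_i=1$ and $\delta_k\to0$, converge, then the phase of the limit lies in $\Lc_i^+$.

Choose coordinates in which $p_i=0$ and the $x_1$-axis bisects the two sectors where $\chi_\Gamma=1$. For small $r_0$ we have $d_\Gamma>0$ on $J\setminus\{0\}$, where $J=[-r_0,r_0]\times\{0\}$. Since $a_i=1$, it holds $z_{\delta,a}>0$ on all of $J$, so $J$ is disjoint from $\operatorname{spt}\mu_0^k$. By (F1) there are $r_1,t_2>0$, independent of $k$, such that the discs $B_{r_1}((\pm r_0,0))$ carry no mass for $t\le t_2$.

Fix $k$ and choose $b\in(0,r_1/2)$ such that $P=(-r_0,r_0)\times(-b,b)$ carries no mass at time zero. We claim that this remains true up to $t_2$. By (F1) the property passes to limits of increasing times. Suppose that it holds up to a time $t<t_2$. Then the part of $P$ with $|x_2|\le b/2$ stays empty a little longer, again by (F1). During this time the function equal to $(b-|x_2|)^3$ in $P$ and to zero elsewhere is $C^2$ and locally convex near the support. So it agrees near the support with a test function $\phi$ for \eqref{brakke}, and $\int\nabla\phi\cdot H\,d\mu_t^k=-\int\operatorname{div}_{\rm tan}\nabla\phi\,d\mu_t^k\le0$. Thus its integral remains zero, which proves the claim.

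Now suppose that the limit phase is not in $\Lc_i^+$. Then for some small $t\in(0,t_2)$ either the $i$-th crossing is of type (R2), or it has opened at time zero with sign $-1$. In both cases Theorem \ref{th_open} shows that the slice contains a smooth arc in $B_{r_0}$ with endpoints on different sides of $J$. All points of this arc are of type (R1) or (R2). By Lemma \ref{lem_basic}, 3.\ and Corollary \ref{cor_cross}, the support of $\mu_t^k$ contains a nearby arc for large $k$. That arc meets $J$, which contradicts the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_degree}]
By Tietze's theorem we extend $\Phi$ to a bounded continuous map on $\Xc$. Let $\delta=\delta(\eps)$ tend to zero so slowly that the suprema in Lemma \ref{lem_face} tend to zero. Set $F^\eps(a)=\Phi(u^\eps_{\delta(\eps),a})$. Since the sets $\Lc_i^\pm$ are compact, there are $\lambda_\eps\to0$ with
\[
\pm F_i^\eps(a)\ge-\lambda_\eps\qquad\text{whenever }a_i=\pm1 .
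\]
The Poincar\'e--Miranda theorem \cite{Miranda} states that a continuous map $Q\to\R^N$ has a zero if, for each $i$, its $i$-th component is non-negative for $a_i=1$ and non-positive for $a_i=-1$. We apply it to $a\mapsto F^\eps(a)+\lambda_\eps a$ and obtain $a^\eps\in Q$ with $F^\eps(a^\eps)\to0$. By (I2) and the continuity of $\Phi$, the solutions $u^\eps:=u^\eps_{\delta(\eps),a^\eps}$ have the required properties.
\end{proof}

\section{Convergence Results}\label{sec_results}
\begin{Theorem}[Classification]\label{th_class}
Let $\Gamma$ be a generic curve with $N$ double points. There is a $T_0>0$, depending only on $\Gamma$, such that the following holds for every potential $f$ as in Section 1.
\begin{enumerate}
\item Every limit flow of \eqref{AC} starting from $\Gamma$ is a flow with reconnections, with multiplicity one, on a maximal interval $[0,T_{\max})$, where $T_{\max}>T_0$. At $T_{\max}$ the curvature blows up, or a tangency or a triple point forms.
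\item The map $(\mu,\chi)\mapsto c(T_0)$ is a homeomorphism from the set of these limit flows, restricted to $[0,T_0]$, onto $[-T_0,T_0]^N$. This set does not depend on $f$.
\end{enumerate}
\end{Theorem}

\begin{Theorem}[Realization]\label{th_real}
Let $(\gamma_t)_{t\in[0,T)}$ be either
\begin{enumerate}
\item a flow with reconnections, or
\item a smooth curve shortening flow of closed immersed curves such that at no time a point has three or more preimages.
\end{enumerate}
Then there are solutions $(u^\eps)_{\eps\in(0,1]}$ of \eqref{AC}, with values in $[-1,1]$ and bounded energy, such that for $\eps\to0$
\[
\mu_t^\eps\to|\gamma_t|\ \text{ as Radon measures},\qquad u^\eps(\cdot,t)\to\chi_{\gamma_t}\ \text{ in }L^1_{\rm loc}(\R^2),
\]
locally uniformly in $t\in[0,T)$.
\end{Theorem}

\begin{Corollary}\label{cor_eight}
Let $\Gamma$ be a generic immersed circle with exactly one double point, for example a figure eight. Let $(\gamma_t)_{t\in[0,T_*)}$ be its maximal smooth curve shortening flow. Then every limit flow starting from $\Gamma$ is of one of the following types, and all of them occur.
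\begin{enumerate}
\item It coincides with $(\gamma_t)$ on $[0,T_*)$.
\item It coincides with $(\gamma_t)$ up to a time $\tau\in[0,T_*)$, at which the crossing opens with a sign $\omega=\pm1$. For all later times it is the classical evolution of the resulting embedded curves, and it is determined by $(\tau,\omega)$.
\end{enumerate}
\end{Corollary}

\begin{Remark}
\begin{enumerate}
\item The proof shows that on $[0,T_0]$ every flow in $\BL$ starting from $\Gamma$ is a limit flow. In this situation \eqref{AC} therefore imposes no selection principle beyond (B1)--(B3).
\item The initial values in Theorem \ref{th_real} are not explicit, and we obtain no rate of convergence. We make no claim about the passage through a triple point or about higher dimensions.
\end{enumerate}
\end{Remark}

\begin{proof}[Proof of Theorem \ref{th_class}]
\emph{Ad 1.} The first assertion follows from Theorem \ref{th_AC} and Lemma \ref{lem_cont}, 1. There are at most $N$ reconnections, and after the last one the flow is a smooth immersed flow. Suppose that its curvature stayed bounded and that the curve at $T_{\max}$ were generic. Then it could be continued as a flow with reconnections, which contradicts Lemma \ref{lem_cont}, 2.

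\emph{Ad 2.} The value $c(T_0)$ determines $c$ on $[0,T_0]$. By Lemma \ref{lem_unique} and Proposition \ref{prop_cont}, the map is thus injective and continuous on the compact set of restrictions of elements of $\Lc$. Given $b\in[-T_0,T_0]^N$, the map $\Phi(\chi)=c(\chi,T_0)-b$ satisfies the assumptions of Theorem \ref{th_degree}. Hence $b$ is attained by a limit flow. So the restricted limit flows are exactly the restrictions of elements of $\Lc$, and $\Lc$ does not depend on $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_real}]
By a diagonal argument it suffices to treat $[0,T_1)$ for each $T_1<T$. For the same reason, the assertion passes to limits of flows with bounded length whose length measures and phases converge uniformly in time.

\emph{Ad 1.} Let $\Gamma=\gamma_0$, and let $c^\gamma$ be the function $c$ of the given flow. On the compact space $\Lc\times[0,T_1]$ consider the continuous function
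\[
e(\chi,t):=\sup_{s\le t}\|\chi(s)-\chi_{\gamma_s}\|_{L^1(\R^2)} .
\]
By Lemma \ref{lem_cont}, 2.\ its zero set lies in the open set $\Oc$. Hence $\{e\le\beta\}\subset\Oc$ for some $\beta>0$. We define
\[
\Phi(\chi):=\int_0^{T_1}\big(\beta-e(\chi,t)\big)_+\big(c(\chi,t)-c^\gamma(t)\big)\,dt,
\]
where the integrand is zero for $e\ge\beta$. This map is continuous by Proposition \ref{prop_cont}. On $\Lc_i^\pm$ we have $c_i(\chi,t)=\pm t$, and therefore $\pm\Phi_i\ge0$. Let $(u^\eps)$ be given by Theorem \ref{th_degree}, and let $(\mu,\chi)$ be one of its limit flows.

The set of $t<T_1$ with $e(\chi,t)<\beta$ is an interval $[0,t')$. On it, $c_i(\chi,\cdot)-c_i^\gamma$ does not change sign. Since $\Phi(\chi)=0$, we get $c(\chi,\cdot)=c^\gamma$ on $[0,t')$. By Lemma \ref{lem_unique} we have $e=0$ there, and so $t'=T_1$ by continuity. Thus every limit flow of the family equals $(|\gamma_t|,\chi_{\gamma_t})$ on $[0,T_1]$, and the whole family converges. The convergence of the measures is uniform in $t$ because of \eqref{locen} and the continuity of the limit.

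\emph{Ad 2.} On a compact time interval, the absence of triple points is stable under perturbations that are small in $W^{1,\infty}$. Generic curves are dense, so we may assume that $\gamma_0$ is generic. By 1.\ it is enough to approximate $(\gamma_t)$, uniformly on $[0,T_1)$, by flows with reconnections starting from $\gamma_0$. We use induction on the number of double points of $\gamma_0$.

If all $\gamma_t$ with $t<T_1$ are generic, there is nothing to prove. Otherwise let $t_*$ be the first time at which this fails. Then two branches are tangent at some point. By Angenent \cite[Part II]{Ang90}, a flow starting from a generic curve has only finitely many self-intersections at each time. Near the tangency we can therefore write the branches as graphical solutions $h_1,h_2$ of small slope on an interval $[-r,r]$. We choose it so that $w=h_1-h_2$ vanishes at time $t_*$ only at $x=0$, and $w(\pm r,t)\ne0$ for $t$ near $t_*$.

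By Sturm's theorem \cite{Ang88}, the number of zeros of $w(\cdot,t)$ strictly decreases across a time with a multiple zero. For $t<t_*$ all zeros are simple. A single simple zero would give opposite signs at $\pm r$, and so the number could not decrease. Hence at a time $t'$ shortly before $t_*$ there are two consecutive zeros $x_1<x_2$. They tend to $0$ for $t'\uparrow t_*$.

We exchange $h_1(\cdot,t')$ and $h_2(\cdot,t')$ on $[x_1,x_2]$. Since $w(0,t_*)=\partial_xw(0,t_*)=0$, this changes $\gamma_{t'}$ by an amount that tends to zero in $W^{1,\infty}$ for $t'\uparrow t_*$. By the theory for locally Lipschitz initial curves \cite{Ang90}, the new curve has a flow which is smooth for $t>t'$, exists up to $T_1$, and stays close to $(\gamma_t)$ in $W^{1,\infty}$. In particular it has no triple points.

Near $x_1$ and $x_2$ the new graphs are initially $\max\{h_1,h_2\}$ and $\min\{h_1,h_2\}$. They separate at once by the strong maximum principle, so these two points are of type (R3). Elsewhere the new flow is smooth down to $t'$. Shortly after $t'$ it is therefore generic and has two fewer double points. We apply the induction hypothesis from such a time on and join the pieces.
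\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_eight}]
As in the preceding proof, a first tangency is preceded by at least two double points. A transversal triple point is preceded by at least three. So $\gamma_t$ is generic for all $t<T_*$. By Theorem \ref{th_class} and Lemma \ref{lem_unique}, a limit flow agrees with $(\gamma_t)$ until $T_*$ or until the crossing opens.

In the second case it is determined by $(\tau,\omega)$ for a short time after $\tau$, and it consists of one or two disjoint embedded curves. By Grayson's theorem \cite{Grayson} each of them stays smooth and embedded until it shrinks to a point, and they remain disjoint. By Lemmas \ref{lem_unique} and \ref{lem_cont} the limit flow follows this evolution. At an extinction time, (F1) and (B2) show that $\mu_t$ is the length measure of the remaining component, if there is one. So the argument can be restarted there.

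The first type occurs by Theorem \ref{th_real}. For the second type, Theorem \ref{th_class}, 2.\ provides a flow starting from $\gamma_\tau$ whose crossing opens at once with sign $\omega$. We join it to $(\gamma_t)_{t\le\tau}$ and apply Theorem \ref{th_real}, 1.
\end{proof}

\end{document}
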